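\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[totalwidth=14cm,totalheight=21cm,hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cone}{\mathcal{C}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{thm}[deff]{Theorem}
\newtheorem{lemma}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}

\begin{document}

\title[Compactifying the space of Blaschke products]{Compactifying the space of Blaschke products\\ by trees and by lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

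\begin{abstract}
We compactify the space of Blaschke products of degree $d$ fixing the origin by the $\R$-trees spanned by the zeros and the preperiodic points, and we prove that the result is a closed ball of dimension $2d-2$. The growth rates of all multipliers extend continuously to its boundary. In contrast, for $d\geq4$ the space bumps into itself in the direct analogue of Thurston's compactification by projectivized lengths, so that it is not the interior of a manifold with boundary there.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The dictionary between Kleinian groups and rational maps pairs Fuchsian groups with Blaschke products, and it suggests that the two should degenerate in similar ways. For Fuchsian groups the picture is due to Thurston. The closure of Teichm\"uller space in the projective space of length functions is a closed ball \cite{FLP}, and the same boundary is obtained by rescaling the hyperbolic plane until it becomes an $\R$-tree \cite{MS,Bes,Pau}.

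The counterpart of Teichm\"uller space is the space $\B_d$ of proper holomorphic maps $f\colon\D\to\D$ of degree $d\geq2$ with $f(0)=0$ and $f(1)=1$. It is an open cell of dimension $2d-2$. On the unit circle each $f\in\B_d$ is conjugate to the map $\sigma(\theta)=d\theta$ of $\R/\Z$ by a canonical marking $x_f$. The periodic cycles $C$ of $\sigma$ play the role of closed curves, and the \emph{length} $L(C,f)$ is the logarithm of the multiplier of $x_f(C)$.

McMullen raised the question of what corresponds to Thurston's boundary in this setting \cite{McMslides}, and he developed two compactifications. One attaches to $\B_d$ a sphere of invariant measures \cite{McMmeasures}. The other attaches branched coverings of ribbon $\R$-trees, which describe the limiting moduli of the maps \cite{McMtrees}. As far as we know, it has remained open whether trees, or lengths, compactify $\B_d$ to a closed ball in arbitrary degree. We show that trees do and that lengths do not.

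Let $0,a_1,\dots,a_{d-1}$ be the zeros of $f$, let $r_j$ be the hyperbolic distance from $0$ to $a_j$, and put $R(f)=\max_j r_j$. For every rational angle $\theta$ we record how long the ray from $0$ to the preperiodic point $x_f(\theta)$ follows the segment $[0,a_j]$, and on which side it leaves. We call these data the \emph{profile} of $a_j$. Dividing the profiles by $1+R(f)$ and taking the closure gives a compactification $\overline{\B}_d$ (Definition~\ref{def:compactification}). Our main result determines its topology.

\begin{bigthm}\label{thm:A}
For every $d\geq 2$, the space $\overline{\B}_d$ is homeomorphic to a closed ball of dimension $2d-2$, with interior $\B_d$.
\end{bigthm}

The homeomorphism is explicit. It sends $a_j$ to the complex number whose modulus is $r_j/(1+R(f))$ and whose argument is an average of the profile. The boundary points have the following geometric meaning.

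\begin{prop}\label{prop:trees}
Suppose that $f_n\in\B_d$ converges to $\xi\in\partial\overline{\B}_d$, and divide the hyperbolic metric by $R(f_n)$.
\begin{enumerate}
\item The zeros and the preperiodic points of $f_n$ on the circle span, in the limit, a pointed metric tree which depends only on $\xi$. Conversely, this marked tree and its planar structure determine $\xi$.
\item For every cycle $C$, the ratio $L(C,f_n)/R(f_n)$ converges to a continuous function of $\xi$.
\end{enumerate}
\end{prop}

It is natural to try to keep only the lengths. Let $\mathcal S$ be the set of cycles of $\sigma$, and consider
\[
\mathcal L\colon\B_d\to\mathbb P(\R_{\geq0}^{\mathcal S}),\qquad \mathcal L(f)=[L(\cdot,f)],
\]
where the target carries the quotient of the product topology. Here the analogy with Teichm\"uller space breaks down.

\begin{bigthm}\label{thm:B}
Let $d\geq4$. There is a point $[\lambda]$ in the closure of $\mathcal L(\B_d)$ such that $\mathcal L^{-1}(U)$ is disconnected for every sufficiently small neighborhood $U$ of $[\lambda]$. In particular, $\mathcal L$ does not extend to a homeomorphism from a manifold with boundary, with interior $\B_d$, onto the closure of $\mathcal L(\B_d)$.
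\end{bigthm}

The lengths forget where the attracting fixed point sits in the limit tree, and for the function $\lambda$ its possible positions form a disconnected set. We do not determine the closure of $\mathcal L(\B_d)$ for $d\leq3$.

The proof of Theorem~\ref{thm:A} has three parts. In Section~\ref{sec:profiles} a comparison argument shows that averaged profiles are global coordinates on $\B_d$. This forces their extension to the boundary to have connected fibers. In Section~\ref{sec:count} we show that a limit tree has at most one free parameter for each zero, besides the numbers $r_j$. In Section~\ref{sec:ball} we deduce that the fibers are points. Theorem~\ref{thm:B} is proved in Section~\ref{sec:lengths}, which depends only on Section~\ref{sec:background}.

\subsection*{Historical remarks}
Lengths of cycles were compared with lengths of geodesics in \cite{McMcycles}. Limits of Blaschke products acting on trees are due to McMullen \cite{McMtrees}; see \cite{DM} for polynomials. Our trees are spanned by a different set of marked points from his invariant trees, and we make no claim about the topology of the space of the latter. Luo \cite{Luo} proved that the main hyperbolic component of polynomials of degree $d\geq4$ bumps into itself. That is an analogue of the self-bumping of a Bers slice and concerns a different closure of $\B_d$. The sequences constructed in Section~\ref{sec:lengths} are of the quasi post-critically finite type studied in his paper.

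We obtain a ball by matching the boundary with the sphere at infinity of a global coordinate system. This scheme is due to Wolf \cite{Wolf} for Teichm\"uller space, and we use it in the product form of Martone, Ouyang and Tamburelli \cite{MOT}, in which all factors are rescaled by the largest one. Bounding the dimension of a space of trees by the rational rank of their lengths is an idea of Gaboriau and Levitt \cite{GL}.

\section{Background}\label{sec:background}

\subsection{Marked Blaschke products}
Let $\varrho$ be the hyperbolic distance of curvature $-1$ on $\D$. We write $P(z,x)=(1-|z|^2)/|x-z|^2$ for the Poisson kernel and $\nu_z$ for harmonic measure seen from $z$. A finite Blaschke product $g$ satisfies the classical identities
\begin{equation}\label{eq:poisson}
|g'(x)|\,P(w,g(x))=\sum_{g(z)=w}P(z,x),\qquad
P(g(z),y)=\sum_{g(x)=y}\frac{P(z,x)}{|g'(x)|},
\end{equation}
where $z,w\in\D$ and $x,y\in\partial\D$.

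A map $f\in\B_d$ is determined by its zeros $a_0=0,a_1,\dots,a_{d-1}$, so $\B_d=\Sym^{d-1}\D$. By \eqref{eq:poisson} we have $1<|f'|\leq de^{R(f)}$ on the circle. If $F\colon\R\to\R$ is smooth, with $F(t+1)=F(t)+d$ and $F'>1$, the contraction principle gives a unique homeomorphism $X$ of $\R$ such that $X(\theta+1)=X(\theta)+1$ and $F(X(\theta))=X(d\theta)$, namely
\begin{equation}\label{eq:conjugacy}
X(\theta)=\lim_{n\to\infty}F^{-n}(d^n\theta).
\end{equation}
When $F$ is the lift of $f$ fixing $0$, we write $X=X_f$ and $x_f=e^{2\pi iX_f}$. These maps depend continuously on $f$.

\subsection{Limit trees}
Fix a nonprincipal ultrafilter, base points $o_n\in\D$ and scales $s_n\to\infty$. The ultralimit of $(\D,o_n,\varrho/s_n)$ is an $\R$-tree $(T,p,\dist)$. In arguments involving $T$, limits and the symbols $o(\cdot)$ and $O(\cdot)$ are taken along the ultrafilter. After a change of coordinates we may assume $o_n=0$.

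The \emph{height} of $z\in T$ is $h(z)=\dist(p,z)$, and $w$ lies \emph{above} $z$ if $z\in[p,w]$. A \emph{direction} at $z$ is a component of $T\setminus\{z\}$. The direction containing $p$ is \emph{downward} and the others are \emph{upward}. The orientation of $\D$ orders the directions at each point cyclically; this is the planar structure of $T$.

A sequence $x_n\in\partial\D$ defines an end $x$ of $T$. If two ends lie in the same direction, then so do all ends on one of the two arcs joining them. The height at which the paths from $p$ to two points or ends separate is the Gromov product
\[
(z|w)=-\lim s_n^{-1}\log|1-\overline{z_n}w_n|.
\]
If $z\neq w$, the modulus may be replaced by $|z_n-w_n|$. The Busemann function of an end is $B_x(z)=h(z)-2(x|z)=-\lim s_n^{-1}\log P(z_n,x_n)$.

\subsection{Limits of Blaschke products}
Let $g_n$ be Blaschke products of a fixed positive degree whose zeros lie within $O(s_n)$ of $0$. By the Schwarz lemma they induce a $1$-Lipschitz map $g\colon T\to T$. The following properties belong to the theory of \cite{McMtrees}. We prove them in the form that we need.

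\begin{lemma}\label{lem:limit}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The preimages of $w\in T$ are the limits of the preimages of $w_n$, and $\dist(g(z),w)=\dist(z,g^{-1}(w))$ for all $z$.
\item The map $g$ is isometric on all sufficiently short segments issuing from a given point $z$. It maps the set of directions at $z$ onto the set of directions at $g(z)$.
\item If some direction at $g(z)$ is the image of only one direction at $z$, then this map of directions is injective and preserves the cyclic order.
\item Let $x$ be an end and put $\varphi(x)=\lim s_n^{-1}\log|g_n'(x_n)|$. Then $g$ maps a terminal part of $[p,x)$ into $[p,g(x))$, lowering heights by $\varphi(x)$. For every $z\in T$ and every end $y$, there is an end $x$ with $g_n(x_n)=y_n$ such that $g$ maps $[z,x)$ isometrically onto $[g(z),y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:poisson}, the preimages of $w_n$ lie within $O(s_n)$ of $0$. The number $\tanh\frac12\varrho(g_n(z),w_n)$ is the product of the numbers $\tanh\frac12\varrho(z,a)$ over these preimages $a$. Hence $\varrho(g_n(z),w_n)=\min_a\varrho(z,a)+O(1)$, which gives (a).

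If $z'$ is close to $z$, the preimage of $g(z)$ nearest to $z'$ is $z$, so $g$ is isometric on $[z,z']$. The segment from $z$ to a nearest preimage of $w$ is mapped isometrically onto $[g(z),w]$. This gives (b).

For (c), choose $w$ in the given direction and normalize the target so that $w_n=0$. The preimages of $w$ nearest to $z$ all lie in one direction. In the source use the upper half-plane, with $z_n=i$ and with this direction containing $\infty$. For some $\epsilon>0$ the nearest zeros satisfy $|a|\geq e^{2\epsilon s_n}$, and the other zeros are farther from $i$ by at least $3\epsilon s_n$. On the ball of radius $\epsilon s_n$ about $i$, put $\Phi=-i\log g_n$. Then
\begin{equation}\label{eq:logderivative}
\Phi'(\zeta)=\sum_a\frac{2\Im a}{(\zeta-a)(\zeta-\bar a)},\qquad
\left|\frac{2\Im a}{(\zeta-a)(\zeta-\bar a)}\right|=\frac{1}{\Im\zeta\,\sinh\varrho(\zeta,a)}.
\end{equation}
A nearest zero contributes $(2+o(1))\Im a/|a|^2$, and the other terms are negligible. Thus $\Phi'=\kappa_n(1+o(1))$ uniformly, with $\kappa_n>0$, and similarly $\Im\Phi=-\log|g_n|\asymp\kappa_n\Im\zeta$. Since the ball is a Euclidean disk, $\Phi(\zeta)-\Phi(\zeta')=\kappa_n(\zeta-\zeta')(1+o(1))$. So $g_n$ changes hyperbolic distances in the ball by $O(1)$, and $g$ is an isometry near $z$. The directions not containing $\infty$ are ordered by real parts, and $\Phi$ respects this order.

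Finally, \eqref{eq:poisson} gives in the limit
\[
\varphi(x)=-\min_{g(a)=p}B_x(a),\qquad B_y(g(z))=\min_x\big(B_x(z)+\varphi(x)\big),
\]
where $x$ runs over the ends with $g_n(x_n)=y_n$. If $z$ is far out on $[p,x)$, then (a) and the first formula give $h(g(z))=h(z)-\varphi(x)$. The second gives $B_{g(x)}(g(z))\leq-h(g(z))$, so $g(z)\in[p,g(x))$. For arbitrary $z$ and $y$, let $x$ realize the minimum in the second formula. Then $B_y\circ g$ decreases at unit speed along $[z,x)$, which proves (d).
\end{proof}

\subsection{Logarithmic limit sets and transversals}
We will use two further results.

\begin{thm}[Alessandrini {\cite[Section 3]{Ale}}]\label{thm:ale}
Let $Z\subset\R_{>0}^N$ be semi-algebraic. The set of all limits of sequences $s_n^{-1}\log z_n$, with $z_n\in Z$ and $s_n\to\infty$, is a finite union of closed convex polyhedral cones.
\end{thm}

\begin{thm}[Rado \cite{Rado}, Perfect \cite{Per}]\label{thm:rado}
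Let $U_1,\dots,U_k$ be nonempty finite subsets of a vector space. The largest dimension spanned by vectors $u_1\in U_1,\dots,u_k\in U_k$ is the minimum over $A\subset\{1,\dots,k\}$ of
$\dim\operatorname{span}\bigcup_{i\in A}U_i+k-|A|$.
\end{thm}

\section{Profiles of zeros}\label{sec:profiles}

In this section we define $\overline{\B}_d$ and construct global coordinates on its interior. For $r\geq0$, let $\psi_r\colon\R\to\R$ be the odd function determined by
\[
\psi_r(t)=\tfrac12\log\big(1+(e^{2r}-1)\sin^2\pi t\big)\quad(0\leq t\leq\tfrac12),\qquad\psi_r(t+1)=\psi_r(t)+2r.
\]
It is continuous, and it is strictly increasing when $r>0$. We identify $\Q/\Z$ with $\Theta=\Q\cap[0,1)$.

Let $a=\tanh(r/2)e^{2\pi i\alpha}$ be a zero of $f\in\B_d$. Its \emph{profile} is the pair $(r,S)$, where
\[
S(\theta)=\psi_r(\alpha-X_f(\theta)),\qquad\theta\in\Theta.
\]
Replacing $\alpha$ by $\alpha+1$ adds $2r$ to $S$. If $\|S(\theta)\|$ denotes the distance from $S(\theta)$ to $2r\Z$, a direct computation gives
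\begin{equation}\label{eq:profile}
\log P(a,x_f(\theta))=r-2\|S(\theta)\|.
\end{equation}
In a limit tree this becomes $(\theta|a)=r-\|S(\theta)\|$. Thus, if one walks around the segment $[p,a]$ along a circuit of length $2r$, then $S(\theta)$ is the position at which one meets the ray to the end $\theta$.

For $0\in E\subset\Theta$, consider the pairs $(r,S)$ with $r\geq0$ and $S\colon E\to\R$, such that $0\leq S(0)-S\leq2r$, and $S=0$ if $r=0$. Let $\Cone_E$ be the set of these pairs modulo $(r,S)\sim(r,S+2r)$. The map $(r,S)\mapsto(re^{\pi iS(0)/r},S(0)-S)$ identifies $\Cone_E$ with a closed cone in $\C\times\R^E$, and we give it the induced topology. The function $r$ is then proper. A probability measure $m$ on $E$ defines a continuous homogeneous map
\[
\pi_m\colon\Cone_E\to\C,\qquad\pi_m(r,S)=r\exp\Big(\frac{\pi i}{r}\int S\,dm\Big),
\]
with value $0$ when $r=0$. For a tuple $\mathbf m=(m_1,\dots,m_{d-1})$ we write $\pi_{\mathbf m}$ for the product map. Let $V\colon\D^{d-1}\to\Cone_\Theta^{d-1}$ be the continuous map sending $(a_1,\dots,a_{d-1})$ to the profiles $(r_j,S_j)$ of these points as zeros of the associated $f\in\B_d$. Let $V_E$ be obtained by restricting the profiles to $E$.

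\begin{prop}\label{prop:coordinates}
For every tuple $\mathbf m$ of probability measures on $\Theta$, the map $\pi_{\mathbf m}\circ V\colon\D^{d-1}\to\C^{d-1}$ is a homeomorphism.
\end{prop}

\begin{proof}
The map is continuous and proper. By invariance of domain it suffices to prove that it is injective. Suppose that $a$ and $\tilde a$ have the same image. Then $r_j=\tilde r_j$, and we may choose the arguments so that $\int S_j\,dm_j=\int\tilde S_j\,dm_j$ for all $j$. Let $k$ be the number of indices $j\geq1$ with $r_j=0$, and from now on let $j$ run over the other indices, of which we may assume there is at least one. By \eqref{eq:poisson} the lift of $f$ is
\[
F(t)=(1+k)t+\beta+\sum_jG_j(t-\alpha_j),
\]
where $G_j$ is a strictly increasing function depending only on $r_j$. The lift $\tilde F$ has the same form, with parameters $\tilde\beta$ and $\tilde\alpha_j$.

Let $c=\max_j(\tilde\alpha_j-\alpha_j)$, and let $i$ be an index realizing the maximum. After exchanging $a$ and $\tilde a$ if necessary, we have $\tilde\beta+kc\geq\beta$. The map $F_c(t)=\tilde F(t+c)-c$ has parameters $\tilde\beta+kc\geq\beta$ and $\tilde\alpha_j-c\leq\alpha_j$, and its conjugacy is $\tilde X-c$.

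Suppose that one of these inequalities is strict. Then $F_c>F$ everywhere. Formula \eqref{eq:conjugacy} gives $\tilde X-c\leq X$, and the relation $X(\theta)=F^{-1}(X(d\theta))$ improves this to $\tilde X-c<X$. Since $\tilde\alpha_i-c=\alpha_i$, we get $\tilde S_i>S_i$ everywhere, contrary to the equality of the integrals. So all the inequalities are equalities and $\tilde X-c=X$. Evaluating at $0$ gives $c=0$, and hence $\tilde a=a$.
\end{proof}

\begin{deff}\label{def:compactification}
The space $\overline{\B}_d$ is the closure of the image of $\B_d$ in $\Sym^{d-1}\Cone_\Theta$ under the map $V/(1+R)$.
\end{deff}

This space is compact and metrizable. By Proposition~\ref{prop:coordinates} and the properness of $R$, it contains $\B_d$ as the dense open subset on which all normalized heights are less than $1$.

\section{Branch points of the limit trees}\label{sec:count}

We now count the parameters of a limit tree. Let $f_n\in\B_d$ have ordered zeros and satisfy $R(f_n)=O(s_n)$. Let $f\colon T\to T$ be the limit, with zeros $a_0=p,a_1,\dots,a_{d-1}$, and put $r_j=h(a_j)$. Each $\theta\in\Theta$ defines an end, again denoted by $\theta$. Distinct angles give distinct ends, because each arc between them covers the circle under a fixed iterate and $|f_n'|\leq e^{O(s_n)}$.

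Fix a positive multiple $N$ of $d$ and put $E=\frac1N\Z/\Z$, so that $\sigma(E)\subset E=\sigma^{-1}(\sigma(E))$. Let $H$ be the convex hull of the zeros and the ends in $E$. Let $H'\subset H$ be the union of the rays from $p$ to the ends in $\sigma(E)$. A \emph{branch point} is a point of $H\setminus\{p\}$ with at least two upward directions in $H$. For $A\subset\{1,\dots,d-1\}$, put
\[
\Gamma_A=\operatorname{span}_\Q\big(\{r_1,\dots,r_{d-1}\}\cup\{(\theta|a_i):\theta\in E,\ i\in A\}\big)\subset\R.
\]

\begin{prop}\label{prop:count}
The heights of the branch points span a $\Q$-subspace of $\R/\Gamma_A$ of dimension at most $d-1-|A|$.
\end{prop}

The proof occupies the rest of the section. We will repeatedly use three consequences of Lemma~\ref{lem:limit}. First, $h(f(z))=\min_k\dist(z,a_k)\leq h(z)$. Second, a direction which $f$ maps downward contains a nearest zero. Third, a direction which $f$ maps to an upward direction of $H'$ contains an end of $E$, as one sees by lifting a ray from a nearby point in that direction.

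\subsection{The periodic subtree}
Let $Y$ be the set of periodic points of $f$ whose orbits lie in $H'$. Height is constant along a periodic orbit, and $H'$ has at most $N$ points at each height. So $f^q$ is the identity on $Y$ for $q=N!$. The set $Y$ is a closed subtree containing $p$, on which $f$ acts isometrically.

On $Y$ the map $f$ alone does not impose enough relations, so we also measure how far $f_n^q$ is from the identity. The Blaschke products $u_n(z)=f_n^q(z)/z$ have a limit $u\colon T\to T$ as in Lemma~\ref{lem:limit}. Let $\Lambda$ be the ray from $p$ to the end $\mathbf 1$ given by the point $1\in\partial\D$, and put
\[
\iota(z)=h(u(z)),\qquad\tau(z)=(u(z)|\mathbf 1).
\]
Thus $\tau\leq\iota$, with equality exactly when $u(z)\in\Lambda$. Moreover $\tau$ is constant on every connected set which $u$ maps off $\Lambda$.

\begin{lemma}\label{lem:displacement}
For all $z\in T$ we have
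\begin{equation}\label{eq:iota}
\iota(z)=\min\{\dist(f^i(z),a_k):0\leq i<q,\ k\geq1\}.
\end{equation}
On $Y$ the functions $\iota$ and $\tau$ are $f$-invariant, and $\tau\geq h$. If $f^q$ moves an upward direction at $v\in Y$ to another upward direction, then $\tau(v)=h(v)$.
\end{lemma}

\begin{proof}
The map $u_n$ is the product of the values of $f_n(z)/z$ at $z,f_n(z),\dots,f_n^{q-1}(z)$. This gives \eqref{eq:iota}, and with it the invariance of $\iota$. For $z\neq p$ we have
\[
\tau(z)=-\lim s_n^{-1}\log|f_n^q(z_n)-z_n|.
\]
If $z\in Y$, then $z_n$ and $f_n^q(z_n)$ lie in a ball of radius $o(s_n)$, so $\tau(z)\geq h(z)$. Since $h(f(z))=h(z)$, the Schwarz lemma gives $|f_n'|\leq e^{o(s_n)}$ on this ball. Hence $\tau(f(z))\geq\tau(z)$, and periodicity forces equality. If $z$ is slightly above $v$ in a direction which is moved, then $\tau(z)=(z|f^q(z))=h(v)$. Now let $z$ tend to $v$.
\end{proof}

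By Lemma~\ref{lem:limit}(b) and (d), we can subdivide $H$ by finitely many \emph{nodes}, including the zeros and the branch points, with the following properties. The tree $Y$ is a union of nodes and edges, which $f$ permutes. The map $f$ sends each open edge isometrically, with monotone height, either into $H'$ or off $H'$. The map $u$ sends each open edge of $Y$ isometrically, with monotone height, either into $\Lambda$ or off $\Lambda$. We orient the edges upward, so that exactly one edge \emph{enters} each node other than $p$ and the remaining edges at that node \emph{leave} it.

\begin{lemma}\label{lem:cycle}
Let $O$ be the orbit of a node $v\in Y\setminus\{p\}$, and suppose that $f$ maps no upward direction at $O$ downward.
\begin{enumerate}[label=(\roman*)]
\item An upward direction at $O$ with a periodic iterate is fixed by $f^q$. Distinct periodic directions at the same point lie in distinct orbits.
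\item An edge leaving $O$ which is not in $Y$ has an iterate, possibly itself, which is an edge mapped off $H'$. If there is such an edge and $v$ is a branch point, then some edge mapped off $H'$ leaves a branch point of $O$.
\end{enumerate}
\end{lemma}

Here an edge leaving $O$ is iterated as a direction.

\begin{proof}
By Lemma~\ref{lem:limit}(c), $f$ acts injectively on the upward directions at $O$ and preserves their linear order at each point. So preperiodic directions are periodic, and they are fixed by the first return map. This is (i).

If all forward iterates of an edge point into $H'$, then its direction is preperiodic, hence periodic, and the edge lies in $Y$. For the last assertion, take the first point $f^i(v)$, $i\geq0$, left by an edge which is mapped off $H'$. Until then, two edges leaving $v$ are carried to two distinct edges.
\end{proof}

\subsection{Free edges}
An edge outside $Y$ is \emph{tied} if $f$ maps it into $H'$ with increasing height. An edge of $Y$ is \emph{tied} if $u$ maps it into $\Lambda$ with increasing height. All other edges are \emph{free}. The \emph{class} of a node or an edge is its orbit if it lies in $Y$, and is the node or edge alone otherwise.

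Unbounded edges are tied, by Lemma~\ref{lem:limit}(d). Indeed, if the ray to $\theta$ lies in $Y$, then $\sigma^q(\theta)=\theta$ and so $u_n(x_{f_n}(\theta))=1$.

\begin{lemma}\label{lem:continue}
If the edge entering a node $v$ is free, then either $v$ is a zero or a free edge leaves the class of $v$.
\end{lemma}

\begin{proof}
Assume that $v$ is not a zero, so that some edge leaves it. Suppose first that $v\notin Y$. If $f(v)\notin H'$, every edge leaving $v$ is free. If $f(v)\in H'$, then $h\circ f$ decreases along the entering edge. So a nearest zero lies above $v$, and the edge towards it is free.

Now suppose that $v\in Y$. An upward direction at its orbit which $f$ maps downward is a free edge. If there is none, Lemma~\ref{lem:cycle}(ii) allows us to assume that all edges leaving the orbit lie in $Y$. If $u(v)\notin\Lambda$, they are all free. If $u(v)\in\Lambda$, then $\iota$ decreases along the entering edge. By \eqref{eq:iota} we then have $\iota(v)=r_k-h(v)>0$ for a zero $a_k$ above some $f^i(v)$. The function $\iota$ decreases along the edge from $f^i(v)$ towards $a_k$, so this edge is free.
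\end{proof}

Fix $A$, and call the zeros $a_i$ with $i\in A$ the \emph{$A$-zeros}. A free edge is \emph{live} if no $A$-zero lies above any edge of its class. A class of nodes is a \emph{source} if more classes of live edges leave it than enter it.

Live edges are bounded, so the number of leaving classes minus the number of entering classes sums to zero over all classes of nodes. By Lemma~\ref{lem:continue}, this difference can be negative only at a zero $a_j$ with $j\geq1$ and $j\notin A$, and there it equals $-1$. Hence \emph{there are at most $d-1-|A|$ sources}.

\subsection{Proof of Proposition~\ref{prop:count}}
To each source, represented by a node $w$, we attach the number $\tau(w)$ if $w\in Y$ and $h(w)\in\Gamma_A$, and the number $h(w)$ otherwise. Let $\Gamma$ be the $\Q$-span of $\Gamma_A$ and these numbers. It contains the heights of all sources. It suffices to show that it contains the heights of all branch points.

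Suppose not, and let $t\notin\Gamma$ be the smallest offending height. No node at height $t$ is a zero or belongs to a source. Let $z\in H$ with $h(z)\leq t$. Either $a_k$ lies above $z$, or the paths to $z$ and $a_k$ separate at a zero or at a branch point lower than $t$. In both cases $\dist(z,a_k)\equiv\pm h(z)$ modulo $\Gamma$. Therefore
\begin{equation}\label{eq:congruence}
h(f(z))\equiv\pm h(z),\qquad\text{and}\qquad\iota(z)\equiv\pm h(z)\ \text{ if }z\in Y\pmod\Gamma.
\end{equation}

\smallskip\noindent\emph{Step 1: no $A$-zero lies above a branch point $v$ of height $t$.}
Suppose that an edge leaving $v$ has no end of $E$ above it. Then it is not in $Y$, and it has a zero above it. A ray of $H'$ lifted from this zero runs down the edge. So the edge is mapped downward and is free, and $f(v)\in H'$. If two edges leaving $v$ are of this kind, then by Lemma~\ref{lem:limit}(c) an upward direction of $H'$ at $f(v)$ has two preimages at $v$, one of which is upward. In all cases, therefore, some end of $E$ lies above $v$.

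Assume that an $A$-zero lies above $v$. Since $t\notin\Gamma_A$, all the $A$-zeros and all the ends of $E$ above $v$ lie in a single direction. Any other edge leaving $v$ is then live, while the entering edge is not. So $v$ belongs to a source, a contradiction.

\smallskip\noindent\emph{Step 2: some branch point of height $t$ lies in $Y$.}
Let $v\notin Y$ be a branch point of height $t$, with entering edge $e$. By Step 1 the free edges at $v$ are live. So at most one free edge leaves $v$, and none does if $e$ is tied. In particular a tied edge leaves $v$, and $f(v)\in H'$. By \eqref{eq:congruence}, $h(f(v))\notin\Gamma$.

Suppose that $e$ is mapped off $H'$. Let $w$ be the highest point of $[p,v)$ which is mapped into $H'$. As $H'$ is convex, $f(w)=f(v)\neq p$. There are three directions of $H$ at $w$: one is mapped downward, one is mapped upward along $H'$, and one leads to $v$. So $w$ is a branch point lower than $t$. Then $h(f(w))\in\Gamma$ by \eqref{eq:congruence}, a contradiction.

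Hence $e$ is mapped into $H'$. Whether $e$ is tied or free, only one direction at $v$ is mapped downward, and at least two are mapped upward along $H'$. By Lemma~\ref{lem:limit}(c), $f(v)$ is a branch point, and it lies in $H'$. Its height is at most $t$ and is not in $\Gamma$, so it equals $t$. There are finitely many branch points. If none of height $t$ lay in $Y$, iteration would produce a periodic orbit of them in $H'$, which is absurd.

\smallskip
From now on $v\in Y$ is a branch point of height $t$, with orbit $O$ and entering edge $e$. If an upward direction at $O$ were mapped downward by $f$, we would have $t=r_k-t$ for some $k$. So Lemma~\ref{lem:cycle} applies.

\smallskip\noindent\emph{Step 3: at most one class of free edges leaves $O$, and if there is one, then $e$ is live.}
Since $O$ is not a source, it suffices to show that no $A$-zero lies above $O$. If all edges leaving $O$ are in $Y$, then every point of $O$ is a branch point and Step 1 applies. Otherwise, by Lemma~\ref{lem:cycle}(ii), a free edge outside $Y$ leaves a branch point of $O$. It is live by Step 1. Hence $e$ is live, and again no $A$-zero lies above $O$.

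\smallskip\noindent\emph{Step 4: the edge $e$ is live, $u$ maps it off $\Lambda$, and $\tau(v)\notin\Gamma$.}
Suppose first that some edge leaving $O$ is not a periodic direction. Then $\tau(v)=t$ by Lemma~\ref{lem:displacement}, and $e$ is live by Lemma~\ref{lem:cycle}(ii) and Step 3. If $u$ mapped $e$ into $\Lambda$, then $\iota$ would decrease along $e$. This would give $t=\tau(v)=\iota(v)=r_k-t$, which is impossible.

Suppose now that all edges leaving $O$ are periodic directions. At most one of their orbits contains a free edge, and by Lemma~\ref{lem:cycle}(ii) the other orbits consist of tied edges of $Y$. The edges leaving $v$ lie in distinct orbits, so one of them, say $\eta$, is a tied edge of $Y$. Thus $u(v)\in\Lambda$, and $\tau(v)=\iota(v)\notin\Gamma$ by \eqref{eq:congruence}.

Consider an upward direction at $v$ which $u$ maps downward. By \eqref{eq:iota}, one of its iterates points to a zero and hence is an edge leaving $O$. So the direction is periodic. Its orbit contains a free edge, because $\iota$ increases along tied edges of $Y$. By Lemma~\ref{lem:cycle}(i) and Step 3 there is at most one such direction, and there is none if $e$ is tied.

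If $e$ is free, then $u$ maps the downward direction at $v$ upward, since $u(v)\in\Lambda$. So in either case only one direction at $v$ is mapped downward, and $u$ is injective on the directions at $v$. Consequently $\eta$ is the only tied edge of $Y$ leaving $v$. The orbit of a second edge leaving $v$ contains a free edge, so $e$ is live. Finally, $u$ maps the downward direction at $v$ to an upward direction different from that of $u(\eta)$. Hence it maps $e$ off $\Lambda$.

\smallskip\noindent\emph{Step 5: $\tau(v)\in\Gamma$.}
Let $[w,v]\subset[p,v]$ be the longest union of live edges whose interior $u$ maps off $\Lambda$. Then $\tau(w)=\tau(v)$. Let $e_+$ be the first edge of $[w,v]$. If $w=p$, then $w$ is a source of height $0$, and $\tau(w)\in\Gamma$ by construction. Otherwise let $e_-$ be the edge entering $w$. There are three cases.
\begin{itemize}
\item \emph{The edge $e_-$ is free but not live.} Then $w$ belongs to a source. Some $A$-zero $a_i$ lies above a point $f^l(w)$ but not above $f^l(e_+)$. For an end $\theta\in E$ above $f^l(e_+)$ we get $h(w)=(\theta|a_i)\in\Gamma_A$. So $\tau(w)\in\Gamma$ by construction.
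\item \emph{The edge $e_-$ is tied.} Then $u(w)\in\Lambda$ and $w$ belongs to a source. Hence $h(w)\in\Gamma$, and $\tau(w)=\iota(w)\in\Gamma$ by \eqref{eq:congruence}.
\item \emph{The edge $e_-$ is live.} By maximality $u(w)\in\Lambda$. So $\iota$ decreases along $e_-$ and increases along $e_+$. Thus $\iota(w)=r_k-h(w)>0$ for a zero $a_k$ above some $f^l(w)$, and the edge towards $a_k$ is not $f^l(e_+)$. Hence $f^l(w)$ is a branch point lower than $t$. Again $h(w)\in\Gamma$ and $\tau(w)=\iota(w)\in\Gamma$.
\end{itemize}
Steps 4 and 5 contradict each other, and the proposition follows.\qed

\section{The closed ball}\label{sec:ball}

We first treat finitely many angles. For $E=\frac1N\Z/\Z$ as above, let $\mathcal P_E\subset\Cone_E^{d-1}$ be the closed cone of all limits of sequences $V_E(a^{(n)})/s_n$, with $a^{(n)}\in\D^{d-1}$ and $s_n\to\infty$. A tuple $\mathbf m$ of probability measures on $E$ is \emph{positive} if each $m_j$ gives positive mass to each point of $E$.

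\begin{prop}\label{prop:finite}
If $\mathbf m$ is positive, then $\pi_{\mathbf m}\colon\mathcal P_E\to\C^{d-1}$ is a homeomorphism.
\end{prop}

\begin{proof}
\emph{The fibers are connected.} Let $\Pi=\pi_{\mathbf m}\circ V$ and $w\in\C^{d-1}$. By Proposition~\ref{prop:coordinates}, the sets
\[
\{V_E(\Pi^{-1}(sw'))/s:\ s\geq n,\ |w'-w|\leq1/n\}
\]
are connected. They are nested and relatively compact, and the intersection of their closures is the fiber over $w$. So every fiber is nonempty and connected. Since $\pi_{\mathbf m}$ is proper, it is a homeomorphism as soon as its fibers are finite.

\smallskip\emph{Polyhedral structure.} For rational $\theta$, the point $x_f(\theta)$ is a solution of an equation $f^{k+l}(x)=f^k(x)$, and it has a fixed position among the solutions on the circle, counted from $1$. It is therefore a semi-algebraic function of the zeros. Choose all arguments $\alpha_j$ in $[0,1]$, so that $|S_j|\leq2r_j$. The vectors $(e^{r_j},e^{S_j(\theta)})_{j,\,\theta\in E}$ then form a semi-algebraic set. By Theorem~\ref{thm:ale}, the rescaled limits of the vectors $(r_j,S_j(\theta))$ form a finite union of convex polyhedral cones $Q$. This union maps properly onto $\mathcal P_E$.

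Let $\xi\in Q$, and let $W_\xi$ be the smallest rational linear subspace containing it. The rank on $W_\xi$ of a set of coordinates equals the dimension of the $\Q$-span of their values at $\xi$. In the limit tree of a sequence defining $\xi$, we have $S_j(\theta)\equiv\pm(\theta|a_j)$ modulo $\Z r_j$, and $(\theta|a_j)$ is $0$, $r_j$ or the height of a branch point. So Proposition~\ref{prop:count} gives, for every $A$ and for $W=W_\xi$,
\begin{equation}\label{eq:hall}
\dim\{(r,S)\in W:\ r_j=0\text{ for all }j,\ S_i=0\text{ for all }i\in A\}\leq d-1-|A|.
\end{equation}
The convex set $Q$ is covered by countably many subspaces $W_\xi$, so it lies in one of them. Hence \eqref{eq:hall} holds for $W=\operatorname{span}Q$.

\smallskip\emph{Generic weights.} Consider the linear map
\[
\ell_{\mathbf m}(r,S)=\Big(r_j,\ \sum_{\theta\in E}m_j(\theta)S_j(\theta)\Big)_{j}\in\R^{2d-2},
\]
which is defined for arbitrary real weights. Apply Theorem~\ref{thm:rado} to the sets of linear forms $U_j=\{S_j(\theta):\theta\in E\}$ on the subspace $\{r=0\}$ of $\operatorname{span}Q$. By \eqref{eq:hall}, one can choose one form from each $U_j$ so that the chosen forms span the dual space. So $\ell_{\mathbf m}$ is injective on $\operatorname{span}Q$ for some weights, and hence for all weights outside a proper algebraic subset.

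Call a positive tuple \emph{generic} if $\ell_{\mathbf m}$ is injective on the span of every $Q$. Rescaling an $m_j$ does not affect this condition, so generic tuples are dense. A value of $\pi_{\mathbf m}$ leaves only finitely many possibilities for $\ell_{\mathbf m}$, because $|S_j|\leq2r_j$. Thus $\pi_{\mathbf m}$ has finite fibers, and is a homeomorphism, for generic $\mathbf m$.

\smallskip\emph{All positive weights.} A generic $\pi_{\mathbf m}$ sends the cones of dimension less than $2d-2$ to null sets. So the cones of dimension $2d-2$ already cover $\mathcal P_E$. Let $Q$ be one of them, and let $J(\mathbf m)$ be the determinant of $\ell_{\mathbf m}$ on $\operatorname{span}Q$ in a fixed basis. The cone $Q$ has a relative interior point at which all $r_j$ are positive. Near this point $Q$ embeds in the manifold $\mathcal P_E$ and so provides a chart. In this chart the orientation of a generic $\pi_{\mathbf m}$ is given by the sign of $J(\mathbf m)$.

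Interpolating the weights shows that all the maps $\pi_{\mathbf m}$ are properly homotopic. So this sign is the same for all generic $\mathbf m$, and $J$ does not change sign on the open orthant of positive weights. But $J$ is a nonzero polynomial which is linear in each $m_j$, and is therefore harmonic. By the maximum principle it has no zero in that orthant. Hence $\pi_{\mathbf m}$ has finite fibers for every positive $\mathbf m$.
\end{proof}

We can now prove Theorem~\ref{thm:A} in the following more precise form.

\begin{thm}\label{thm:ball}
Let $m$ be a probability measure on $\Theta$ giving positive mass to every point. Then $\pi_m$ induces a homeomorphism of pairs
\[
(\overline{\B}_d,\B_d)\longrightarrow(\Sym^{d-1}\overline\D,\Sym^{d-1}\D).
\]
In particular, $\overline{\B}_d$ is a closed ball of dimension $2d-2$ with interior $\B_d$.
\end{thm}

\begin{proof}
Let $Z\subset\Cone_\Theta^{d-1}$ be the closure of the image of $\D^{d-1}$ under $V/(1+R)$, and let $\pi\colon Z\to\overline\D^{\,d-1}$ be given by $\pi_m$ in each factor. By Proposition~\ref{prop:coordinates}, $\pi$ maps the image of $\D^{d-1}$ homeomorphically onto the open polydisk. It maps the rest of $Z$ to the boundary, and it is onto by compactness.

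Suppose that two boundary points $\xi=(r_j,S_j)_j$ and $\tilde\xi=(r_j,\tilde S_j)_j$ have the same image. Choose representatives with $\int S_j\,dm=\int\tilde S_j\,dm$. Each difference $S_j-\tilde S_j$ then either vanishes identically or takes both signs. Choose $E=\frac1N\Z/\Z$, with $d\mid N$, so that every nonzero difference takes both signs on $E$. There is a positive tuple $\mathbf m$ on $E$ with $\int(S_j-\tilde S_j)\,dm_j=0$ for all $j$. By Proposition~\ref{prop:finite}, $\xi$ and $\tilde\xi$ restrict to the same point of $\mathcal P_E$. So each difference is constant on $E$, and none takes both signs there. Hence $\xi=\tilde\xi$.

Thus $\pi$ is a homeomorphism. It commutes with permutations of the factors, so it descends to the symmetric products. Finally, identify $\Sym^{d-1}\C$ with the space $\C^{d-1}$ of monic polynomials. Each nontrivial orbit of the action of $\R_{>0}$ on the roots meets the boundary of $\Sym^{d-1}\overline\D$ once and the unit sphere once. Rescaling along the orbits identifies $\Sym^{d-1}\overline\D$ with the closed unit ball.
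\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
Order the zeros so that $f_n$ converges in the closed polydisk $Z$, to a point which we again call $\xi$. Let $z$ and $w$ be two zeros, two distinct marked preperiodic points, or one of each. The function $-\log|1-\bar zw|/(1+R)$ is continuous and bounded on the open polydisk. Its cluster values at $\xi$ therefore form an interval. By Proposition~\ref{prop:count} with $A=\{1,\dots,d-1\}$, they lie in the countable $\Q$-span of the coordinates of $\xi$. So the interval is a point. All Gromov products thus converge to limits depending only on $\xi$, and these limits determine the metric tree.

Conversely, the profile of $a_j$ is read from the planar tree by walking around $[p,a_j]$, as explained after \eqref{eq:profile}. This proves (1). For (2), formulas \eqref{eq:poisson} and \eqref{eq:profile} give
\[
\lim_{n\to\infty}\frac{L(C,f_n)}{R(f_n)}=\sum_{\theta\in C}\max\Big(0,\ \max_j\big(r_j-2\|S_j(\theta)\|\big)\Big).\qedhere
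\]
\end{proof}

\section{The length spectrum compactification}\label{sec:lengths}

In this last section $d\geq4$, and we prove Theorem~\ref{thm:B}. The fixed points of $\sigma$ cut $\R/\Z$ into open arcs $I_1,\dots,I_{d-1}$, numbered in cyclic order. For a periodic angle $\theta$ which is not fixed, define $k(\theta)$ by $\theta\in I_{k(\theta)}$.

Put $l_1=l_2=4$ and $l_k=1$ for $k\geq3$. Put $\delta_{jk}=l_j+l_k$ for $j\neq k$, and $\delta_{kk}=0$. These are the distances between the tips of a star with legs of lengths $l_k$. We define $\lambda(C)=0$ for fixed points, and
\[
\lambda(C)=\sum_{\theta\in C}\delta_{k(\theta)k(\sigma\theta)}
\]
for all other cycles.

\subsection{Trees with many short cycles}
The image of $I_k$ under $\sigma$ covers the circle once and $I_k$ a second time. So the angles whose orbits stay in $\overline{I_k}$ form a Cantor set $\overline{K}_k$, on which $\sigma$ is the full shift on two symbols, with the lexicographic order. Let $K_k$ be its set of periodic points other than the endpoints of $I_k$. We use the following elementary facts.
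\begin{itemize}
\item The set $K_k$ is dense in $\overline K_k$ and accumulates on each of its points from both sides. It has $2^l-2$ points of period dividing $l$.
\item The map $\sigma$ is topologically mixing on $\overline K_k$, and it does not preserve the cyclic order of $K_k$.
\item A gap of $\overline K_k$ in $I_k$ is mapped to a gap or to the complement of $\overline{I_k}$. So if $J$ is a small neighborhood of a point or of the closure of a gap, then $\sigma(J)$ misses infinitely many points of $K_k$.
\end{itemize}

\begin{lemma}\label{lem:short}
Let $f_n\in\B_d$, and choose $o_n$ and $s_n\to\infty$ so that $f_n^{-1}(o_n)$ lies within $O(s_n)$ of $o_n$. Suppose that $L(C,f_n)=o(s_n)$ for all cycles contained in the sets $K_k$. Then the limit $f\colon T\to T$ has fixed points $c_1,\dots,c_{d-1}$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The ends in $K_k$ lie in distinct directions at $c_k$, and $f$ acts on these directions as $\sigma$ does.
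\item No direction at $c_k$ contains both a rational end of $I_k$ and a point $c_j$.
\item For every cycle $C$ of period at least two,
\[
\lim L(C,f_n)/s_n=\sum_{\theta\in C}\dist(c_{k(\theta)},c_{k(\sigma\theta)}).
\]
\item If all the $c_k$ coincide, then this point has no preimage but itself.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugate so that $o_n=0$. Then Lemma~\ref{lem:limit} applies, and as in Section~\ref{sec:count} distinct rational angles give distinct ends. By Lemma~\ref{lem:limit}(d), a terminal part of the ray to any $\theta\in K_k$ is fixed by an iterate of $f$. Since $f$ is $1$-Lipschitz, so is the whole line between two such ends. Hence $f$ acts isometrically on the convex hull of $K_k$.

Suppose that this hull branches at two points. The segment between them is fixed by an iterate $f^l$, so $\sigma^l$ preserves the set of ends of $K_k$ on each side of its midpoint. Each side contains two ends of $K_k$, and hence all the ends of $K_k$ in a nonempty open subset of $\overline K_k$. This contradicts mixing. So the hull branches at a single point $c_k$, which gives (i).

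A direction at $c_k$ containing $c_j$ contains ends of $K_j$. If it also contained an end of $I_k$, it would contain an arc reaching an endpoint of $I_k$, and hence infinitely many ends of $K_k$. This proves (ii).

Now let $\eta$ be a direction at $c=c_k$ which contains a preimage $z$ of $c$. We claim that $\eta$ contains no rational end of $I_k$, and that the $c_j$ do not all coincide. Otherwise, by (i), the limiting angles of the ends in $\eta$ are confined to a point or to the closure of a gap of some $\overline K_j$ with $c_j=c$. Let $J$ be a slightly larger open arc with rational endpoints, such that $\sigma(J)$ misses infinitely many points of $K_j$. The endpoints of $J$ are not in $\eta$. Hence, for some $\epsilon>0$,
\[
\nu_{f_n(z_n)}\big(x_{f_n}(\sigma J)\big)\geq\nu_{z_n}\big(x_{f_n}(J)\big)\geq1-e^{-\epsilon s_n}.
\]
So all ends outside $\sigma(J)$ lie in one direction at $c$, contrary to (i). This proves the claim, and with it (iv).

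For $\theta\in I_k$ rational, the claim shows that $c_k$ minimizes $B_\theta$ on $f^{-1}(c_k)$. The first identity in \eqref{eq:poisson} then gives $\varphi(\theta)=B_{\sigma\theta}(c_k)-B_\theta(c_k)$. Summing over $C$ and regrouping, we find
\[
\lim L(C,f_n)/s_n=\sum_{\theta\in C}\big(B_{\sigma\theta}(c_{k(\theta)})-B_{\sigma\theta}(c_{k(\sigma\theta)})\big).
\]
By (ii), this is the formula in (iii).
\end{proof}

\subsection{Two approaches to $\lambda$}
Fix angles $\theta_k\in K_k$, and consider the continuous function
\[
\Delta(f)=|x_f(\theta_1)-x_f(\theta_3)|-|x_f(\theta_2)-x_f(\theta_3)|
\]
on $\B_d$. Its sign tells which of the two long legs of the star is closer to the fixed point $0$.

\begin{prop}\label{prop:exist}
There are sequences $f_n^\pm\in\B_d$ with $\mathcal L(f_n^\pm)\to[\lambda]$ and $\Delta(f_n^\pm)\to\pm2$.
\end{prop}

\begin{proof}
Let $\epsilon=e^{-n}$ and $s_n=n$. Put $h_1=2$, $h_2=6$ and $h_k=3$ for $k\geq3$. Put $\zeta_1=-1$, and $\zeta_k=e^{ik\epsilon^2}$ for $k\geq2$. With $t_k=1-\epsilon^{2h_k}$, consider the Blaschke factors
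\[
\phi_k(z)=\frac{t_k\zeta_k-z}{\zeta_k-t_kz}=1-(1-t_k)\frac{\zeta_k+z}{\zeta_k-t_kz}.
\]
Let $f_n(z)=z\,e^{i\gamma}\prod_k\phi_k(z)$, where $\gamma=O(\epsilon^4)$ is chosen so that $e^{i\gamma}\prod_{j\neq2}\phi_j(\zeta_2)=1$.

Near $\zeta_k$ use the coordinate $z=\zeta_k\exp(i\epsilon^{h_k}w)$. For bounded $w$ we have
\[
e^{i\gamma}\prod_{j\neq k}\phi_j(z)=1+o(\epsilon^{h_k}).
\]
Indeed, for $k\neq2$ each factor is $1+O(\epsilon^4)$, while for $k=2$ the product equals $1$ at $\zeta_2$ and has derivative $O(\epsilon^2)$ nearby. For $w\neq0$ we have $\phi_k(z)=1-2i\epsilon^{h_k}/w+o(\epsilon^{h_k})$. So in this coordinate $f_n$ converges to $g(w)=w-2/w$, locally uniformly on $\C\setminus\{0\}$.

For bounded real $w$, the quantity $|\phi_k-1|$ is at least a constant multiple of $\epsilon^{h_k}$. So $f_n$ has no fixed point there for large $n$. It follows that $P(t_k\zeta_k,x)\to0$ at all fixed points $x$ on the circle, and hence the lengths of the fixed points tend to $0$.

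The map $g^l$ has a repelling real fixed point between any two consecutive ones among its $2^l-1$ finite poles. These $2^l-2$ points persist for $f_n$ and have bounded multipliers. Their orbits stay in the arc between fixed points which contains $\zeta_k$. So they are all the points of period dividing $l$ whose orbits stay in that open arc. Taking $l=2$ shows that different points $\zeta_k$ lie in different arcs. We conjugate $f_n$ by a rotation so that $f_n\in\B_d$ and the arc containing $\zeta_k$ is $x_{f_n}(I_k)$.

Lemma~\ref{lem:short} now applies with $o_n=0$. The point $c_k$ is represented by $w=i$, so it lies at height $h_k$ on the ray to $\zeta_k$. The rays to the $\zeta_k$ with $k\geq2$ separate from each other at height $2$, and from the ray to $\zeta_1$ at height $0$. Thus $\dist(c_j,c_k)=\delta_{jk}$. Since this holds for every ultrafilter, $L(\cdot,f_n)/n\to\lambda$. By construction $\Delta(f_n)\to2$.

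The reflection of $\R/\Z$ in the common endpoint of $I_1$ and $I_2$ commutes with $\sigma$ and preserves $\lambda$. The corresponding mirror images of the $f_n$ form the second sequence.
\end{proof}

\begin{prop}\label{prop:separate}
There is no sequence $f_n\in\B_d$ with $\mathcal L(f_n)\to[\lambda]$ and $\Delta(f_n)=0$.
\end{prop}

\begin{proof}
Suppose that $L(\cdot,f_n)/t_n\to\lambda$, with $t_n>0$, and that $\Delta(f_n)=0$. Write $x_n=x_{f_n}$.

\smallskip\noindent\emph{Step 1: the limit tree contains the star.}
Let $o_n$ be the center of the ideal triangle spanned by the images under $x_n$ of three chosen angles in $K_1$. Let $s_n=1+\max\varrho(o_n,z)$, where $z$ runs over $f_n^{-1}(o_n)$. By \eqref{eq:poisson} we have $L(C,f_n)=O(s_n)$, so $t_n=O(s_n)$.

Suppose that $s_n$ is bounded along a subsequence. Conjugating $o_n$ to $0$, we extract a limiting Blaschke product of degree $d$. The derivatives are bounded, so the points of $x_n(K_1)$ remain distinct in the limit, and their multipliers tend to $1$. This is impossible, since by Fatou's theorem a rational map of degree $d\geq2$ has finitely many nonrepelling cycles. So $s_n\to\infty$, and Lemma~\ref{lem:short} applies, with $c_1$ represented by $o_n$.

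Let $\kappa=\lim t_n/s_n$. For $j\neq k$ there is a cycle of period two meeting $I_j$ and $I_k$, so $\dist(c_j,c_k)=\kappa\delta_{jk}$. The point $c_1$ has a preimage at distance $1$, so $\kappa>0$ by Lemma~\ref{lem:short}(iv). We may therefore replace $s_n$ by $t_n$. Then the $c_k$ are the tips of a star with legs of lengths $l_k$. Its center $b$ is represented by the center $b_n$ of the ideal triangle with vertices $x_n(\theta_1),x_n(\theta_2),x_n(\theta_3)$. Let $c_{k,n}$ represent $c_k$, and put $\rho_n=\varrho(0,b_n)$. We do not assume that $\rho_n=O(s_n)$.

Since $\Delta(f_n)=0$, the point $0$ lies on the axis of symmetry of this triangle through $x_n(\theta_3)$. Hence $\varrho(0,c_{k,n})=\rho_n+4s_n+o(s_n)$ for $k=1,2$. These two points are fixed in the limit, so $g_n(z)=f_n(z)/z$ satisfies
\begin{equation}\label{eq:small}
|g_n(c_{k,n})-1|\leq e^{-\rho_n-4s_n+o(s_n)},\qquad k=1,2.
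\end{equation}

\smallskip\noindent\emph{Step 2: the position of the zeros.}
Say that $z_n$ lies \emph{beyond} $c_k$ if the geodesic $[b_n,z_n]$ passes within $o(s_n)$ of $c_{k,n}$. If it does not, Lemma~\ref{lem:short}(ii) gives $\nu_{z_n}(x_n(J))\to0$ for every compact arc $J\subset I_k$. Choose such arcs $J'\subset J$, so that $J'$ is longer than $1/d$ and $\sigma|_J$ covers $J'$ twice. If no zero of $g_n$ lay beyond $c_k$, integrating \eqref{eq:poisson} over $x_n(J')$ and $x_n(J)$ would give
\[
\nu_0(x_n(J'))\geq1-o(1),\qquad\nu_0(x_n(J))\geq1+\nu_0(x_n(J'))-o(1),
\]
which is absurd. So we may number the $d-1$ zeros of $g_n$ in such a way that $a_{k,n}$ lies beyond $c_k$. By \eqref{eq:small}, the zeros $a_{1,n}$ and $a_{2,n}$ are then at distance at least $\rho_n+4s_n-o(s_n)$ from the geodesic $[c_{1,n},c_{2,n}]$.

We claim that
\begin{equation}\label{eq:near}
\varrho(b_n,a_{k,n})\leq\rho_n+3s_n\qquad\text{for some }k\geq3.
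\end{equation}
Otherwise all zeros of $g_n$ are at distance at least $\varrho(0,c_{3,n})+s_n-o(s_n)$ from $c_{3,n}$. By \eqref{eq:logderivative}, on the ball of radius $s_n/4$ about $c_{3,n}$ the function $g_n$ then differs from a unimodular constant by $o(1-|z|)$. So on this ball $f_n$ is within hyperbolic distance $o(1)$ of a rotation, and $f$ preserves the cyclic order of the directions at $c_3$. This contradicts Lemma~\ref{lem:short}(i).

\smallskip\noindent\emph{Step 3: the short legs move $c_1$ or $c_2$.}
Pass to the upper half-plane, sending $x_n(\theta_1)$ and $x_n(\theta_2)$ to $0$ and $\infty$ in a suitable order, and $x_n(\theta_3)$ to $1$. We may take $c_{1,n}$ and $c_{2,n}$ to be the points $z_\pm=ie^{\pm4s_n}$. Since $I_1$ and $I_2$ are adjacent, the points $x_n(\theta_k)$ with $k\geq3$ are all positive, and they have size $e^{o(s_n)}$. The zero $a_{k,n}$ is exponentially close to $x_n(\theta_k)$. So its argument $\omega_k\in(0,\pi)$ tends to $0$, and $\omega_k=e^{-\varrho(b_n,a_{k,n})+o(s_n)}$.

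For $k\geq3$, the factor $(\zeta-a_{k,n})/(\zeta-\overline{a_{k,n}})$ of $g_n$ equals $e^{2i\omega_k+o(\omega_k)}$ at $z_-$ and $e^{o(\omega_k)}$ at $z_+$. By \eqref{eq:logderivative} and Step 2, the logarithms of the two remaining factors vary by at most $e^{-\rho_n-4s_n+o(s_n)}$ between $z_-$ and $z_+$. The $\omega_k$ are all positive, so they cannot cancel, and \eqref{eq:near} gives
\[
\left|\frac{g_n(z_-)}{g_n(z_+)}-1\right|=(2+o(1))\sum_{k\geq3}\omega_k\geq e^{-\rho_n-3s_n-o(s_n)}.
\]
This contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The space $\mathbb P(\R^{\mathcal S}_{\geq0})$ is first countable. By Proposition~\ref{prop:separate}, $[\lambda]$ has a neighborhood $U_0$ such that $\Delta$ does not vanish on $\mathcal L^{-1}(U_0)$. By Proposition~\ref{prop:exist}, $\Delta$ takes both signs on $\mathcal L^{-1}(U)$ for every neighborhood $U\subset U_0$ of $[\lambda]$. Hence $\mathcal L^{-1}(U)$ is disconnected. The last assertion follows, because every point of a manifold with boundary has arbitrarily small neighborhoods which meet the interior in a connected set.
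\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} D. Alessandrini, \emph{Logarithmic limit sets of real semi-algebraic sets}, Adv. Geom. \textbf{13} (2013), 155--190; arXiv:0707.0845.

\bibitem{Bes} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. \textbf{56} (1988), 143--161.

\bibitem{DM} L. DeMarco and C. T. McMullen, \emph{Trees and the dynamics of polynomials}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 337--383.

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem{GL} D. Gaboriau and G. Levitt, \emph{The rank of actions on $\R$-trees}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{28} (1995), 549--570.

\bibitem{Luo} Y. Luo, \emph{On geometrically finite degenerations I: boundaries of main hyperbolic components}, J. Eur. Math. Soc. \textbf{26} (2024), 3793--3861.

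\bibitem{MOT} G. Martone, C. Ouyang and A. Tamburelli, \emph{A closed ball compactification of a maximal component via cores of trees}, arXiv:2110.06106.

\bibitem{McMslides} C. T. McMullen, \emph{Complex dynamics on the unit disk}, lecture slides, Harvard University.

\bibitem{McMmeasures} C. T. McMullen, \emph{A compactification of the space of expanding maps on the circle}, Geom. Funct. Anal. \textbf{18} (2009), 2101--2119.

\bibitem{McMtrees} C. T. McMullen, \emph{Ribbon $\R$-trees and holomorphic dynamics on the unit disk}, J. Topol. \textbf{2} (2009), 23--76.

\bibitem{McMcycles} C. T. McMullen, \emph{Dynamics on the unit disk: short geodesics and simple cycles}, Comment. Math. Helv. \textbf{85} (2010), 723--749.

\bibitem{MS} J. W. Morgan and P. B. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. \textbf{120} (1984), 401--476.

\bibitem{Pau} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. \textbf{94} (1988), 53--80.

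\bibitem{Per} H. Perfect, \emph{A generalization of Rado's theorem on independent transversals}, Proc. Cambridge Philos. Soc. \textbf{66} (1969), 513--515.

\bibitem{Rado} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. Oxford \textbf{13} (1942), 83--89.

\bibitem{Wolf} M. Wolf, \emph{The Teichm\"uller theory of harmonic maps}, J. Differential Geom. \textbf{29} (1989), 449--479.

\end{thebibliography}

\end{document}
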